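\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\gO}{\Omega}
\newcommand{\orb}{\operatorname{orb}}
\newcommand{\aut}{\operatorname{aut}}

\begin{document}

\title[First moments determine minimum weights]{First moments determine minimum weights:\\ Kahn--Kalai theorems without the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Give the edges of $K_n$ independent exponential weights. We show that for every graph $H$ the expected weight of the lightest copy of $H$ is, up to a universal constant, $\int_0^1\max_{F\sub H}\log(1/\E_pX_F)\,dp$, where $\E_pX_F$ is the expected number of copies of $F$ in $G_{n,p}$. We also determine, up to a universal constant, the expected minimum weight of a member of an arbitrary set system; here the answer is a first moment formula of majorizing measure type. Both results hold for $\ell_r$ costs with a loss of $O(r)$, which is best possible, and for $r$ logarithmic they become the ``second'' Kahn--Kalai theorem and the Park--Pham theorem.
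\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

Let $H$ be a graph with at least one edge and at most $n$ vertices. For $F\sub H$, write $N(H,F)$ for the number of copies of $F$ in $H$ and $\E_pX_F$ for the expected number in $G_{n,p}$, and set
\[
\Phi_H(p)=\max_{F\sub H}\ \log\frac{1}{\E_pX_F}.
\]
(The empty $F$ is allowed, so $\Phi_H\ge0$. Our conventions are collected at the end of this section.) Markov's inequality gives
\begin{equation}\label{markov}
\pr(G_{n,p}\supseteq H)\le e^{-\Phi_H(p)},
\end{equation}
and $H$ is \emph{$q$-sparse}, in the language of Dubroff, Kahn and Park \cite{DKP,DKP2}, exactly when $\Phi_H(q)=0$.

The ``second'' conjecture of Kahn and Kalai \cite{KK} says that these elementary counts nearly locate the threshold $p_c(H)$ for containing $H$: if $H$ is $q$-sparse, then
\begin{equation}\label{KK2}
p_c(H)=O(q\log(3e_H)).
\end{equation}
After progress in \cite{MNSZ,DKP,DKP2,Tran}, this was recently proved in \cite{OAI}. Its counterpart for arbitrary set systems is the theorem of Park and Pham \cite{PP}. In both results the logarithm is sometimes needed, even for graphs that are far from spanning \cite{Dub}, so first moments do not determine the order of a threshold.

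Here we show that they \emph{do} determine, in complete generality, the order of the corresponding optimization problem. Let $\cH$ be a nonempty family of nonempty subsets of a finite set $\gO$, let $(\xi_x:x\in\gO)$ be independent exponential variables of mean 1, and for $r\ge1$ put
\[
Z_r(\cH)=\min_{S\in\cH}\Big(\sum_{x\in S}\xi_x^r\Big)^{1/r}.
\]
When $\cH$ consists of the copies of $H$ in $K_n$ we write $Z_r(H)$. Thus $Z_1$ is the usual minimum weight, while thresholds correspond to $r=\infty$.

The minimum weight has a long history, mostly one family at a time: see e.g.\ \cite{Walkup,Aldous} for assignments, \cite{Frieze} for spanning trees, \cite{Wastlund} for Hamilton cycles, \cite{FPS} for fixed subgraphs and \cite{FLD} for factors. The closest general result is that of Frankston, Kahn, Narayanan and Park \cite{FKNP}: $\E Z_1(\cH)=O(\ell q)$ if $\cH$ has members of size at most $\ell$ and supports a $q$-spread measure. This is sharp in important cases, but it has no matching lower bound and can be off by a power of $n$.

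\begin{thm}\label{thm:graph}
There is a fixed $K$ such that for every $n$ and every graph $H$ as above,
\[
\frac14\int_0^1\Phi_H(p)\,dp\ \le\ \E Z_1(H)\ \le\ K\int_0^1\Phi_H(p)\,dp .
\]
\end{thm}

\noindent
Nothing is assumed about the size, degrees or symmetries of $H$. The theorem also has a consequence with no weights in it: on average over $p$, the bound \eqref{markov} has the right exponent up to a constant factor.

\begin{cor}\label{cor:avg}
There is a fixed $K$ such that for every $n$ and $H$,
\[
\int_0^1\log\frac1{\pr(G_{n,p}\supseteq H)}\,dp\ \le\ K\int_0^1\Phi_H(p)\,dp .
\]
\end{cor}

A general family has no isomorphism types, so one must decide how a union bound should divide its budget among the subsets of $\gO$. For a probability measure $\mu$ on $2^{\gO}$, let
\[
\varphi_\mu(S,p)=\max_{B\sub S}\ \log^+\frac{\mu(B)}{p^{|B|}} .
\]

\begin{thm}\label{thm:general}
There is a fixed $K$ such that for every $\cH$,
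\[
\gamma(\cH)/32\ \le\ \E Z_1(\cH)\ \le\ K\gamma(\cH),
\qquad\text{where}\qquad
\gamma(\cH)=\sup_\mu\,\min_{S\in\cH}\int_0^1\varphi_\mu(S,p)\,dp .
\]
\end{thm}

\noindent
So a single union bound always gives the order of the minimum weight. The form of $\gamma$ is modeled on the majorizing measure theorem for suprema of Gaussian processes \cite{Tal}.

Both theorems are the case $r=1$ of a statement that shows how the logarithm of the threshold theory comes about. Set
\[
\gamma_r(\cH)=\sup_\mu\,\min_{S\in\cH}\Big(\int_0^1rp^{r-1}\varphi_\mu(S,p)\,dp\Big)^{1/r},
\qquad
\Lambda_r(H)=\Big(\int_0^1rp^{r-1}\Phi_H(p)\,dp\Big)^{1/r}.
\]

\begin{thm}\label{thm:r}
There is a fixed $K$ such that for all $r\ge1$,
\begin{enumerate}
\item[(a)] $\gamma_r(\cH)/32\le\E Z_r(\cH)\le Kr\gamma_r(\cH)$ for every $\cH$;
\item[(b)] $\Lambda_r(H)/64\le\E Z_r(H)\le Kr\Lambda_r(H)$ for every $n$ and $H$.
\end{enumerate}
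\end{thm}

As an illustration we evaluate the formula of Theorem~\ref{thm:graph} for trees.

\begin{cor}\label{cor:tree}
For every tree $T$ on $n\ge 2$ vertices, $\ \E Z_1(T)=\Theta\big(n^{-1}\sum_xd_T(x)^2\big)$.
\end{cor}

\noindent
\emph{Remarks.}
(a) Theorem~\ref{thm:r}(b) contains \eqref{KK2}. If $H$ is $q$-sparse then $\Phi_H(p)\le e_H\log^+(q/p)$, so $\Lambda_r(H)\le qe_H^{1/r}$. Taking $r=\log(3e_H)$, we find that with probability at least $1/2$ some copy of $H$ has all its weights $O(q\log(3e_H))$.

\noindent
(b) Similarly, Theorem~\ref{thm:r}(a) contains the results of \cite{PP} and \cite{FKNP} mentioned above. Suppose $\cH$ is not \emph{$q$-small}; that is, whenever $\sum_{B\in\cG}q^{|B|}\le1/2$, some $S\in\cH$ contains no member of $\cG$. (This holds if $\cH$ supports a $q$-spread measure.) Applying this to $\cG=\{B\ne\emptyset:\mu(B)\ge(2q)^{|B|}\}$ gives
\begin{equation}\label{notsmall}
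\gamma_r(\cH)\le2q\ell^{1/r},
\end{equation}
where $\ell=\max_{S\in\cH}|S|$. Now take $r=\log(3\ell)$ and $r=1$ respectively.

\noindent
(c) The factor $r$ is needed in both parts of Theorem~\ref{thm:r}. Also, the integral in Theorem~\ref{thm:graph} can exceed the bound coming from any one subgraph by a factor of order $\log n$. See Section~\ref{sec:trees} for both points.

\noindent
(d) The counting conjecture of \cite{DKP,DKP2} compares $\Phi_H(p)$ with $\max_{F\sub H}\log(N(H,F)/\E_pX_F)$. The latter lies between the two integrands in Corollary~\ref{cor:avg}, so the corollary gives an integrated form of that comparison. We do not prove the conjecture itself, and we do not determine thresholds to within constant factors.

\medskip\noindent
\textbf{Outline and preview.}
Section~\ref{sec.prelim} sets up the sprinkling and proves the lower bounds. The upper bounds in parts (a) and (b) of Theorem~\ref{thm:r} are proved in Sections~\ref{sec:general} and~\ref{sec:graphs}, which are independent of each other, and Section~\ref{sec:trees} treats the examples.

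Section~\ref{sec:general} is built on the minimal fragments of \cite{PP}. (Fragments at several densities were used by Pham \cite{Pham} for selector processes.) There are two changes. A fragment must keep track of the cost already incurred, and we arrange this without having to encode that cost. And a fragment that fails to shrink does not end the process: it is charged to $\mu$ and passed on to the next density.

Section~\ref{sec:graphs} uses Tran's cores \cite{Tran} and the second moment approach to the spread lemma of Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ2}. The idea of shrinking all layers of a chain of cores at once is, as we understand it, the one behind \cite{OAI}, and we do not claim it as new. What we add is a chain that runs through all densities, with sizes controlled by $\Phi_H$, and a way for these densities to share one set of weights. All proofs are self-contained.

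\subsection*{Usage}
Graphs have no isolated vertices and are identified with their edge sets; $v_F$ and $e_F$ count the vertices and edges of $F$. Logarithms are natural and $\log^+y=\max\{\log y,0\}$. A random set $A$ (or its law) is \emph{$q$-spread} if $\pr(A\supseteq B)\le q^{|B|}$ for all $B$. Implied constants are universal, and we have not tried to optimize any constants.

\section{Preliminaries}\label{sec.prelim}

The only property of graphs we need is symmetry. So in this section and in Section~\ref{sec:graphs}, $H$ is any nonempty subset of $\gO$, and some group acts on $\gO$. The \emph{copies} of $F\sub\gO$ are the sets in its orbit, $\orb(F)$ is their number, and
\[
\Phi(p)=\Phi_H(p)=\max_{F\sub H}\ \log\frac1{\orb(F)p^{|F|}} .
\]
The graph case is that of $S_n$ acting on $E(K_n)$, and our results apply equally to (e.g.) hypergraphs of any uniformity.

The functions $\Phi$ and $\varphi_\mu(S,\cdot)$ make sense for all $p>0$. They are nonnegative and nonincreasing, and vanish for $p\ge1$. We will often use
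\begin{equation}\label{int}
\int_0^\infty rp^{r-1}\log^+(b/p)\,dp=b^r/r\qquad(b>0).
\end{equation}
Note that $0<\gamma_r(\cH)<\infty$, since $\mu$ may charge every singleton and $\varphi_\mu(S,p)\le|\gO|\log^+(1/p)$.

We regard $\xi_x$ as the first point of a rate 1 Poisson process on $(0,\infty)$, these processes being independent. An interval of length $t$ then determines a \emph{$t$-sample}: the set $W$ of those $x$ whose process has a point in the interval. Disjoint intervals give independent samples, and $\xi_x$ is at most the right endpoint of the interval whenever $x\in W$. The elements of $\gO$ lie in $W$ independently, each with probability $\pi=1-e^{-t}$, and
\begin{equation}\label{odds}
\lambda:=\pi/(1-\pi)=e^t-1\ge t .
\end{equation}

\begin{prop}\label{prop:median}
If $\pr(Z_r(\cH)\le z)\ge1/2$, then $\E Z_r(\cH)\le2z$.
\end{prop}

\begin{proof}
If $\xi^1,\ldots,\xi^k$ are independent copies of $\xi$, then $(k\min_i\xi^i_x:x\in\gO)$ has the law of $\xi$. Since $Z_r$ is increasing and homogeneous in the weights, $\pr(Z_r>kz)\le\pr(Z_r>z)^k\le2^{-k}$. Thus $\E Z_r\le z\sum_{k\ge0}2^{-k}$.
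\end{proof}

The lower bounds use the functions
\[
f_p(u)=p^{-1}\exp[-2\log^+(2u/p)]\qquad(p,u>0).
\]
We have $\int_0^\infty f_p(u)\,du=1$, and so $\E f_p(\xi_x)\le1$.

\begin{prop}\label{prop:lower}
For any $\cH$ and $r\ge1$, $\ \E Z_r(\cH)\ge\gamma_r(\cH)/32$.
\end{prop}

\begin{proof}
Let $0<g<\gamma_r(\cH)$, choose $\mu$ with $\int_0^\infty rp^{r-1}\varphi_\mu(S,p)\,dp\ge g^r$ for every $S\in\cH$, and set $a=g/4$. Let
\[
M_p=\sum_B\mu(B)\prod_{x\in B}f_p(\xi_x),\qquad R=\int_0^arp^{r-1}\log^+M_p\,dp .
\]
Comparing $M_p$ with its individual terms gives, for every $S$ and $p$,
\begin{equation}\label{phiM}
\varphi_\mu(S,p)\le\log^+M_p+2\sum_{x\in S}\log^+(2\xi_x/p).
\end{equation}

With probability at least $1/2$ we have both
\begin{enumerate}
\item[(i)] $R\le g^r/2$, and
\item[(ii)] every $B$ with $\mu(B)>a^{|B|}$ has an element of weight more than $a/4$.
\end{enumerate}
Indeed, $\E M_p\le1$ and $\log^+y\le y/e$ give $\E R\le a^r/e\le g^r/(4e)$, so (i) fails with probability less than $1/4$. The sets in (ii) are nonempty, so (ii) fails with probability at most $\sum(a/4)^{|B|}\le\sum\mu(B)/4\le1/4$, the sums being over these sets.

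Assume (i) and (ii), and let $S\in\cH$. If $\varphi_\mu(S,a)>0$, then by (ii) $S$ has an element of weight more than $g/16$. Otherwise $\varphi_\mu(S,\cdot)$ vanishes on $[a,\infty)$, and \eqref{phiM} and \eqref{int} give
\[
g^r\le R+2\sum_{x\in S}(2\xi_x)^r,
\]
whence $\sum_{x\in S}\xi_x^r\ge(g/8)^r$. So $\pr(Z_r\ge g/16)\ge1/2$.
\end{proof}

The next observation, combined with Proposition~\ref{prop:lower}, gives the lower bound in Theorem~\ref{thm:r}(b).

\begin{prop}\label{prop:LG}
If $\cH$ is the family of copies of $H$, then $\gamma_r(\cH)\ge\Lambda_r(H)/2$.
\end{prop}

\begin{proof}
For $1\le t\le|H|$, let $F_t$ be a $t$-subset of $H$ with $\orb(F_t)$ minimum. Let $\mu$ give mass $2^{-t}/\orb(F_t)$ to each copy of $F_t$, and its remaining mass to $\emptyset$. Every $S\in\cH$ contains a copy of each $F_t$, so $\varphi_\mu(S,p)\ge\Phi(2p)$.
\end{proof}

Finally, write $P_\cH(p)$ for the probability that a $p$-random subset of $\gO$ contains a member of $\cH$.

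\begin{prop}\label{prop:prob}
For any $\cH$, $\ \int_0^1\log(1/P_\cH(p))\,dp\le4\,\E Z_1(\cH)$.
\end{prop}

\begin{proof}
Let $S^*$ be a member of minimum weight. Given $\xi$, put each $x$ in a set $W$ independently with probability $pf_p(\xi_x)$ (which is at most 1). Unconditionally, the elements lie in $W$ independently, each with probability at most $p$. So, by Jensen's inequality,
\[
P_\cH(p)\ge\pr(S^*\sub W)\ge\exp\Big[-2\,\E\sum_{x\in S^*}\log^+(2\xi_x/p)\Big].
\]
Now take logarithms and integrate, using \eqref{int}.
\end{proof}

With \eqref{markov} this gives the lower bound in Theorem~\ref{thm:graph}, and it shows that Corollary~\ref{cor:avg} follows from the upper bound. So, apart from the examples, only the two upper bounds of Theorem~\ref{thm:r} remain.

\section{General families}\label{sec:general}

Here we prove the upper bound in Theorem~\ref{thm:r}(a). Let $L=200$, $N=|\gO|$, and
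\[
p_0=4\gamma_r(\cH),\qquad p_k=2^{-k/r}p_0 .
\]

\subsection{Set-up and definitions}
Starting at time 0, lay down consecutive intervals of lengths $Lp_N,Lp_{N-1},\ldots,Lp_0$, and let $W_N,\ldots,W_0$ be the corresponding samples. (So indices \emph{decrease} with time.) Since $1-2^{-1/r}\ge1/(2r)$, the interval for $W_k$ ends by time $2Lrp_k$. Thus
\begin{equation}\label{weight}
x\in W_k\ \Longrightarrow\ \xi_x^r\le(2Lrp_0)^r2^{-k}.
\end{equation}

For $0\le k\le N+1$, $x\in\gO$ and $T\sub\gO$, set (with $\min\emptyset=\infty$)
\[
c_k(x)=\min\{2^{-j}:k\le j\le N,\ x\in W_j\},\qquad
C_k(T)=\min_{S\in\cH}\sum_{x\in S\sm T}c_k(x).
\]
So $C_k(T)$ is the cost of completing $T$ to a set containing a member of $\cH$, using only $W_N,\ldots,W_k$. In particular $C_{N+1}(S)=0$ for $S\in\cH$, and \eqref{weight} gives
\begin{equation}\label{ZC}
Z_r(\cH)^r\le(2Lrp_0)^r\,C_0(\emptyset).
\end{equation}

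For $0\le k\le N$, $Y\sub\gO$ and an integer $m\ge0$, let $\chi_k(Y,m)$ minimize $C_{k+1}$ among the subsets of $Y$ of size at most $m$, with ties broken by a fixed ordering of $2^\gO$. The function $\chi_k$ does not depend on $W_k$.

\begin{mydef}
Let $\cG_k$ be the family of sets $T\sub\gO\sm W_k$ for which $|T|>k$ and
\[
T\sub\chi_k(W_k\cup T,m)\quad\text{for some }m<4|T| .
\]
\end{mydef}

\noindent
\textbf{Plan.}
We first show that the families $\cG_k$ are usually small enough to be built into a measure $\mu$. The definition of $\gamma_r$ then supplies an $S\in\cH$ containing only small members of the $\cG_k$'s, and we trade the elements of this $S$, round by round, for elements of the samples.

\subsection{The measure}

\begin{lem}\label{lem:mass}
With probability at least $1/2$,
\begin{equation}\label{mass}
\sum_{k=0}^N\sum_{T\in\cG_k}(ep_k)^{|T|}\le1 .
\end{equation}
\end{lem}

\begin{proof}
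Fix $k$ and $t>k$, and condition on $W_N,\ldots,W_{k+1}$. The expected number of $t$-sets in $\cG_k$ is $\sum\pr(W_k=W)$, summed over the pairs $(W,T)$ for which $|T|=t$ and $T\in\cG_k$ when $W_k=W$. By \eqref{odds}, each term is at most $(Lp_k)^{-t}\pr(W_k=W\cup T)$.

Given $Y=W\cup T$, the pair is determined by $T$, which is a subset of one of the sets $\chi_k(Y,m)$ with $m<4t$. So each $Y$ comes from at most $\sum_{m<4t}2^m<16^t$ pairs, and the expected number of $t$-sets in $\cG_k$ is at most $(16/(Lp_k))^t$.

For each $t$ there are at most $t$ relevant values of $k$. So the left side of \eqref{mass} has expectation at most $\sum_{t\ge1}t(16e/L)^t<1/2$, and Markov's inequality gives the lemma.
\end{proof}

From now on fix samples satisfying \eqref{mass}. There is then a probability measure $\mu$ with $\mu(T)\ge(ep_k)^{|T|}$ whenever $T\in\cG_k$. By the definition of $\gamma_r$, some $S\in\cH$ has
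\[
\int_0^\infty rp^{r-1}\varphi_\mu(S,p)\,dp\le\gamma_r(\cH)^r\le p_0^r/4 .
\]
Let $m_k$ be the largest size of a member of $\cG_k$ contained in $S$, with $m_k=0$ if there is none. For $p\le p_k$ we have $\varphi_\mu(S,p)\ge m_k$. Since $p_k^r-p_{k+1}^r=2^{-k-1}p_0^r$, it follows that
\begin{equation}\label{msum}
\sum_{k=0}^N2^{-k}m_k\le1/2 .
\end{equation}

\subsection{Fragments}
We now define $S=T_{N+1}\supseteq T_N\supseteq\cdots\supseteq T_0$, writing $t_k=|T_k|$. Given $T_{k+1}$, call $U\sub\gO$ a \emph{substitute} if
\[
|U|\le t_{k+1}\quad\text{and}\quad C_{k+1}(U)\le C_{k+1}(T_{k+1}).
\]
Let $T_k$ be an inclusion-minimal subset of $T_{k+1}$ for which $W_k\cup T_k$ contains a substitute. (This makes sense because $T_{k+1}$ is itself a substitute.)

\begin{lem}\label{lem:step}
For $0\le k\le N$,
\[
C_k(T_k)\le C_{k+1}(T_{k+1})+2^{-k}t_{k+1}
\qquad\text{and}\qquad
t_k\le\max\{t_{k+1}/4,\ k,\ m_k\}.
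\]
\end{lem}

\begin{proof}
Let $U\sub W_k\cup T_k$ be a substitute, and let $S'\in\cH$ attain $C_{k+1}(U)$. Each element of $S'\sm T_k$ lies in $S'\sm U$ or in $U\cap W_k$. We have $c_k\le c_{k+1}$ on the first of these sets and $c_k\le2^{-k}$ on the second, which gives the first inequality.

By minimality, $T_k$ is disjoint from $W_k$ and is contained in \emph{every} substitute $U\sub W_k\cup T_k$, since $U\sm W_k$ could have been used in place of $T_k$. One such substitute is $\chi_k(W_k\cup T_k,t_{k+1})$. So if $t_k>\max\{t_{k+1}/4,k\}$, then $T_k\in\cG_k$, and hence $t_k\le m_k$.
\end{proof}

To finish, let $a_j=\max\{j,m_j\}$ for $j\le N$ and $a_{N+1}=N+1$ (so $a_{N+1}\ge t_{N+1}$). Lemma~\ref{lem:step} and induction give
\[
t_k\le\max_{j\ge k}4^{k-j}a_j .
\]
By \eqref{msum}, $4^{-j}a_j\le1/2$ for every $j$, so $T_0=\emptyset$. Summing the first inequality of the lemma, and using \eqref{msum} again, we have
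\[
C_0(\emptyset)\le2\sum_{k=1}^{N+1}2^{-k}t_k
\le2\sum_j4^{-j}a_j\sum_{k\le j}2^k
\le4\sum_j2^{-j}a_j\le4(2+1/2)=10 .
\]
So by \eqref{ZC}, $Z_r(\cH)\le80Lr\gamma_r(\cH)$ whenever \eqref{mass} holds. Lemma~\ref{lem:mass} and Proposition~\ref{prop:median} now give $\E Z_r(\cH)\le160Lr\gamma_r(\cH)$. This proves Theorem~\ref{thm:r}(a), and with it Theorem~\ref{thm:general}.\qed

\section{Graphs}\label{sec:graphs}

Here we prove the upper bound in Theorem~\ref{thm:r}(b). It is not a special case of part (a), because the measure found in Section~\ref{sec:general} need not respect the symmetries of $\gO$. In this section $L=2^{33}$.

\subsection{Set-up and definitions}
For $y>0$ let
\[
\theta(y)=\prod_{j\ge1:\ 2^jy\ge1}\big(1-8^{-2^jy}\big)^{-1}.
\]
Then $1\le\theta(y)\le2$, and
\begin{equation}\label{theta}
\theta(y/2)=\theta(y)/(1-8^{-y})\quad\text{for }y\ge1 .
\end{equation}

\begin{mydef}[Scheme]\label{def:scheme}
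Let $q>0$ and $m\ge0$ be real. A \emph{$(q,m)$-scheme} is a finite rooted tree with all leaves at the same depth $d\ge0$, in which each node $v$ other than the root has a \emph{label} $A(v)\sub\gO$, and each non-leaf $u$ has a probability measure $\nu_u$ on its children. With $y_i=8^{i-d}m$, we require:
\begin{enumerate}
\item[(i)] the labels on any path from the root are pairwise disjoint;
\item[(ii)] labels at depth $i$ have size at most $y_i$;
\item[(iii)] if $u$ has depth $i-1$ and $v$ has law $\nu_u$, then $A(v)$ is $\theta(y_i)q$-spread.
\end{enumerate}
An \emph{outcome} is the union of the labels on a path from the root to a leaf.
\end{mydef}

\noindent
By (ii), outcomes have size at most $2m$.

\subsection{Cores}

\begin{lem}\label{lem:core}
For any $G\sub H$ and $q>0$ there is an $F\sub G$ with
\begin{equation}\label{coresize}
|F|\le\Phi(2^{-20}q)
\end{equation}
and the following property: for each copy $F'$ of $F$ there is a $(q,|G|)$-scheme such that $F'\cup U$ is a copy of $G$ for every outcome $U$.
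\end{lem}

\begin{proof}
For $J\sub H$ and $B\sub\gO$, let $\sigma_J(B)$ be the probability that a uniform copy of $J$ contains $B$. This depends only on the orbit of $B$. By double counting it is the number of copies of $B$ in $J$ divided by $\orb(B)$, and so is at most $2^{|J|}/\orb(B)$.

Following \cite{Tran}, let $c(J)$ maximize $\sigma_J(B)q^{-|B|}$ over all $B\sub\gO$. The maximum is at least 1 (take $B=\emptyset$), so by symmetry we may assume $c(J)\sub J$. If $B=c(J)$ has $|B|>|J|/8$, then $\orb(B)q^{|B|}\le2^{|J|}\le2^{8|B|}$, whence
\[
\Phi(2^{-20}q)\ge12|B|\log2\ge8|B|\ge|J| .
\]
So if we start with $G$ and apply $c$ until we reach a set $F$ satisfying \eqref{coresize}, we get
\[
G=F_d\supseteq\cdots\supseteq F_0=F,\qquad F_{i-1}=c(F_i),\qquad|F_i|\le8^{i-d}|G| .
\]
(Possibly $d=0$. The process stops because $\emptyset$ satisfies \eqref{coresize}.)

The nodes at depth $i$ of our scheme are the sequences $F'=F'_0\sub\cdots\sub F'_i$ in which each $F'_j$ is a copy of $F_j$. Such a node has label $F'_i\sm F'_{i-1}$, its children are the sequences extending it, and each $\nu_u$ is uniform. Only (iii) needs checking. Given $F'_{i-1}$, the next label can contain $B$ only if $B\cap F'_{i-1}=\emptyset$, and then does so with probability
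\[
\sigma_{F_i}(F'_{i-1}\cup B)/\sigma_{F_i}(F'_{i-1})\le q^{|B|},
\]
by the maximality of $c(F_i)$.
\end{proof}

\subsection{Shrinking a scheme}

\begin{lem}\label{lem:halve}
Let $\cS$ be a $(q,m)$-scheme and $W$ an $Lq$-sample. With probability at least $7/8$ there is a $(q,m/2)$-scheme each of whose outcomes is $U\sm W$ for some outcome $U$ of $\cS$.
\end{lem}

\begin{proof}
Labels at depths $i$ with $y_i<1$ are empty. Passing to the subtree below a node at the last such depth, we may assume $y_i\ge1$ for all $1\le i\le d$. If $d=0$ there is nothing to prove.

We define \emph{good} nodes from the bottom up, starting with the leaves, which are all good. Let $u$ have depth $i-1$. For a child $v$ of $u$, a \emph{replacement} for $v$ is a good child $w$ of $u$ with
\[
A(w)\sm W\sub A(v)\quad\text{and}\quad|A(w)\sm W|\le y_i/2 .
\]
Say $u$ is good if its children with no replacement have $\nu_u$-measure at most $8^{-y_i}$, and \emph{bad} otherwise. Whether $u$ is good depends only on the intersection of $W$ with the labels strictly below $u$.

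\begin{claim}\label{cl:good}
A node $u$ of depth $i-1$ is bad with probability at most $8^{-y_i}$.
\end{claim}

\begin{proof}
We use downward induction on $i$, and write $y=y_i$. Each child of $u$ is bad with probability at most $8^{-8y}$ (trivially so if $i=d$). Let $v$ have law $\nu_u$ and be independent of $W$. By Markov's inequality it is enough to show
\begin{equation}\label{norep}
\pr(v\text{ has no replacement})\le2^{-6y}.
\end{equation}

With $\pi$ and $\lambda\ge Lq$ as in \eqref{odds}, and $w$ running over the children of $u$, set
\[
D(Y)=\sum_w\nu_u(w)\,\pi^{-|A(w)|}\,\mathbf 1_{\{A(w)\sub Y\}} .
\]
Then $\pr(W\cup A(v)=Y)=D(Y)\pr(W=Y)$ for every $Y$, and so
\begin{equation}\label{Dsmall}
\pr\big(D(W\cup A(v))\le2^{-7y}\big)\le2^{-7y}.
\end{equation}

Now fix $v$. Each $w$ contributing to $D(W\cup A(v))$ has $A(w)\sm W=T$ for some $T\sub A(v)$, and there are at most $2^y$ possible $T$'s. For a given $T$, the expected total contribution of these $w$'s is
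\[
\sum_{w:\,A(w)\supseteq T}\nu_u(w)\,\pi^{-|A(w)|}\,\pi^{|A(w)|-|T|}(1-\pi)^{|T|}
\le(2q/\lambda)^{|T|}\le2^{-32|T|}.
\]
By (i), the event that $w$ is bad is independent of $W\cap A(w)$. So if we count only bad $w$'s, this bound may be multiplied by $8^{-8y}$. Thus the $w$'s that are bad or have $|A(w)\sm W|>y/2$ contribute, in expectation, at most
\[
2^y\big(2^{-24y}+2^{-16y}\big)\le2^{-14y},
\]
and their contribution exceeds $2^{-7y}$ with probability at most $2^{-7y}$.

If $v$ has no replacement, then this contribution is all of $D(W\cup A(v))$. So, with \eqref{Dsmall}, the left side of \eqref{norep} is at most $2\cdot2^{-7y}\le2^{-6y}$.
\end{proof}

In particular the root is good with probability at least $7/8$. In this case we build the new scheme from the top down, beginning with the root. At a retained (good) node $u$ of depth $i-1$, fix one replacement for each child that has one, and retain just these replacements. Give a retained $w$ the label $A(w)\sm W$. Let $\nu'_u$ be the law of the replacement of $v$, where $v$ has law $\nu_u$ conditioned on having a replacement.

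Each retained node of depth less than $d$ has a retained child, and the new tree satisfies (i) and (ii) with $m/2$ in place of $m$. The new label of the replacement of $v$ is contained in $A(v)$. So under $\nu'_u$ the label contains a given $B\ne\emptyset$ with probability at most
\[
(\theta(y_i)q)^{|B|}/(1-8^{-y_i})\le(\theta(y_i/2)q)^{|B|}
\]
(see \eqref{theta}), which is (iii). The statement about outcomes is clear.
\end{proof}

\begin{cor}\label{cor:iterate}
Let $\cS$ be a $(q,m)$-scheme and $W_1,W_2,\ldots$ independent $Lq$-samples. There is an outcome $U$ of $\cS$, depending on the samples, for which $U\sub\bigcup_sW_s$ almost surely and
\[
\E\,|U\sm(W_1\cup\cdots\cup W_s)|\le2m(9/16)^s\quad\text{for all }s\ge0 .
\]
\end{cor}

\begin{proof}
Let $\cS_0=\cS$. Obtain $\cS_s$ by applying Lemma~\ref{lem:halve} to $\cS_{s-1}$ and $W_s$, and take $\cS_s=\cS_{s-1}$ if the conclusion of the lemma fails. Then $\cS_s$ is a $(q,m_s)$-scheme, where $m_0=m$ and $\E m_s\le(1/8+7/16)^sm$.

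Almost surely there is a first $s^*$ with $m_{s^*}<1/2$, and $U_{s^*}=\emptyset$ is an outcome of $\cS_{s^*}$. Working backward, choose outcomes $U_s$ of $\cS_s$ with $U_{s-1}\sm W_s\sub U_s$, and let $U=U_0$. Then $U\sm(W_1\cup\cdots\cup W_s)$ is contained in $U_s$ for $s\le s^*$ and is empty from then on, so it always has size at most $2m_s$.
\end{proof}

\subsection{Combining the densities}
Since $\Phi(p)\to\infty$ as $p\to0$, we may fix an integer $j_0\le0$ with $|H|\le\Phi(2^{j_0-21})$. Let $G_{j_0}=H$, and for $j_0\le j\le20$ let $G_{j+1}$ be the set given by Lemma~\ref{lem:core} for $G=G_j$ and $q=2^j$. Then
\begin{equation}\label{Gj}
|G_j|\le\Phi(2^{j-21})\quad\text{for }j_0\le j\le21 .
\end{equation}
In particular $G_{21}=\emptyset$.

Next we divide up the time axis. Let $b=3\lceil r\rceil$ and $\tau=bL$. For each $j\in[j_0,20]$ and $i\ge1$, reserve an interval
\[
I_{j,i}\sub[\tau2^{j+i},\tau2^{j+i+1})\quad\text{of length }\tau2^j .
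\]
These can all be made disjoint, since those with $j+i=l$ have total length at most $\sum_{j<l}\tau2^j=\tau2^l$. Cut each $I_{j,i}$ into $b$ equal parts. For each $j$, listing the parts of $I_{j,1},I_{j,2},\ldots$ in order gives a sequence $W^j_1,W^j_2,\ldots$ of $L2^j$-samples. All these samples are independent, and
\begin{equation}\label{deadline}
x\in W^j_1\cup\cdots\cup W^j_{bi}\ \Longrightarrow\ \xi_x\le\tau2^{j+i+1}.
\end{equation}

For $j=20,19,\ldots,j_0$ in turn, suppose we have chosen a copy $G'_{j+1}$ of $G_{j+1}$ using only samples with superscripts greater than $j$. Apply Corollary~\ref{cor:iterate}, with the samples $W^j_s$, to the scheme that Lemma~\ref{lem:core} provides for $G'_{j+1}$. This gives a set $U^j$ for which $G'_j=G'_{j+1}\cup U^j$ is a copy of $G_j$.

Since $(9/16)^b\le4^{-r}$, the expected number of elements of $U^j$ missed by the first $b(i-1)$ of the samples $W^j_s$ is at most $2|G_j|4^{-r(i-1)}$. Classifying the elements of $U^j$ by the least $i$ for which the hypothesis of \eqref{deadline} holds, we get
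\[
\E\sum_{x\in U^j}\xi_x^r\le\sum_{i\ge1}2|G_j|\,4^{-r(i-1)}\big(\tau2^{j+i+1}\big)^r\le4|G_j|\big(\tau2^{j+2}\big)^r .
\]
On the other hand, \eqref{Gj} and the monotonicity of $\Phi$ give
\[
\Lambda_r(H)^r\ge\sum_j|G_j|\big(2^{(j-21)r}-2^{(j-22)r}\big)\ge\frac12\sum_j|G_j|\,2^{(j-21)r}.
\]
Since $\bigcup_jU^j$ is a copy of $H$, it follows that $\E[Z_r(H)^r]\le8(2^{23}\tau\Lambda_r(H))^r$. By Jensen's inequality, $\E Z_r(H)\le2^{26}\tau\Lambda_r(H)$, and $\tau\le6Lr$. This proves Theorem~\ref{thm:r}(b), and so also Theorem~\ref{thm:graph} and Corollary~\ref{cor:avg}.\qed

\section{Trees and matchings}\label{sec:trees}

We return to graphs, and write $d(x)$ for $d_T(x)$.

\begin{proof}[Proof of Corollary~\ref{cor:tree}]
By Theorem~\ref{thm:graph} it is enough to estimate $\int_0^\infty\Phi_T$.

\medskip\noindent
\emph{Upper bound.}
Let $F\sub T$ have $c$ components, so that $v_F=e_F+c\le2e_F$, and root each component. An automorphism of $F$ can be specified by choosing the images of the roots and then, moving away from the roots, the image of each vertex among the neighbors of the image of its parent. Hence
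\[
\aut(F)\le n^c\prod_{xy\in F}\max\{d(x),d(y)\}.
\]
Since $\orb(F)=n(n-1)\cdots(n-v_F+1)/\aut(F)\ge(n/e)^{v_F}/\aut(F)$, this gives
\[
\frac1{\E_pX_F}\le\prod_{xy\in F}\frac{e^2\max\{d(x),d(y)\}}{np},
\]
and so
\begin{equation}\label{treeup}
\Phi_T(p)\le\sum_xd(x)\log^+\frac{e^2d(x)}{np}.
\end{equation}
By \eqref{int}, $\int\Phi_T\le e^2n^{-1}\sum_xd(x)^2$.

\medskip\noindent
\emph{Lower bound.}
Since $\E_pX_T\le n^np^{n-1}\le(2np)^{n-1}$, we have $\Phi_T(p)\ge(n-1)\log^+(1/(2np))$, whence
\begin{equation}\label{treetriv}
\textstyle\int\Phi_T\ge1/4 .
\end{equation}

For $D\in\{1,2,4,\ldots\}$, let $h_D$ be the number of vertices of degree at least $2D$. If we root $T$, each of these has at least $D$ children, and at least half of them have depths of the same parity. So $T$ contains a union $F$ of $h\ge h_D/2$ vertex-disjoint $D$-edge stars. If $p\le D/(e^3n)$ and $h\ge ne^{1-D}$, then
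\[
\E_pX_F\le\frac1{h!}\Big(n\binom nDp^D\Big)^h\le\Big(\frac{en}h\,e^{-2D}\Big)^h\le e^{-Dh}.
\]
So, whatever the value of $h$, we have $\Phi_T(p)\ge D(h_D/2-ne^{1-D})$ for $p\le D/(e^3n)$. Integrating over the disjoint intervals $(D/(2e^3n),D/(e^3n)]$ gives
\[
\int\Phi_T\ge\frac1{4e^3n}\sum_DD^2h_D-O(1).
\]
Finally $\sum_DD^2h_D\ge\sum_{x:\,d(x)\ge2}(d(x)/4)^2$, so $n^{-1}\sum_xd(x)^2=O(1+\int\Phi_T)$, which is $O(\int\Phi_T)$ by \eqref{treetriv}.
\end{proof}

We close with the two examples promised in Remark (c).

\medskip\noindent
\emph{Many densities can matter.}
The expected number of copies of $F$ with weight at most $z$ is at most $\orb(F)z^{e_F}/e_F!$. This yields a lower bound on $\E Z_1(H)$ of order $z_F=e_F\orb(F)^{-1/e_F}$ for each nonempty $F\sub H$. Taking $p=\orb(F)^{-1/e_F}/e$ shows that $z_F\le e\sup_pp\,\Phi_H(p)$.

Now let $T$ be a spanning tree with $\lfloor n4^{-j}/10\rfloor$ vertices of degree $2^j$ for each $j\ge2$, and all other degrees at most 2. By \eqref{treeup}, $\Phi_T(p)=O(1/p)$, so $z_F=O(1)$ for every $F\sub T$. But Corollary~\ref{cor:tree} gives $\E Z_1(T)=\Theta(\log n)$. (Since $T$ has a vertex of degree $\Theta(\sqrt n)$, the upper bound of \cite{FKNP} is here of order at least $\sqrt n$.)

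\medskip\noindent
\emph{The factor $r$ is needed.}
Let $n$ be large and even, $H$ a perfect matching, $\cH$ the family of its copies, and $1\le r\le\log n$. A uniform member of $\cH$ contains $k$ given edges with probability at most $[(n-1)(n-3)\cdots(n-2k+1)]^{-1}\le(2e/n)^k$. So by \eqref{notsmall} and Proposition~\ref{prop:LG}, both $\gamma_r(\cH)$ and $\Lambda_r(H)$ are $O(n^{1/r-1})$.

A given vertex lies on no edge of weight less than $r/(2n)$ with probability at least $e^{-r/2}\ge n^{-1/2}$. By the usual second moment calculation for isolated vertices, with high probability there are at least $ne^{-r/2}/2$ such vertices. In that case
\[
Z_r(H)\ge\big(ne^{-r/2}/4\big)^{1/r}\frac r{2n}\ge\frac{r\,n^{1/r-1}}{14}.
\]

\begin{thebibliography}{99}

\bibitem{Aldous}
D. Aldous, The $\zeta(2)$ limit in the random assignment problem, \emph{Random Structures Algorithms} 18 (2001), 381--418.

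\bibitem{Dub}
Q. Dubroff, Thresholds vs.\ expectation thresholds for non-spanning graphs, arXiv:2602.00278.

\bibitem{DKP}
Q. Dubroff, J. Kahn and J. Park, On the ``second'' Kahn--Kalai Conjecture, arXiv:2508.14269.

\bibitem{DKP2}
Q. Dubroff, J. Kahn and J. Park, On the ``second'' Kahn--Kalai Conjecture: cliques, cycles, and trees, arXiv preprint, October 2025.

\bibitem{FLD}
L. Federico and J. Larsson Danielsson, Minimal $H$-factors and covers, \emph{Combin. Probab. Comput.} (2025).

\bibitem{FKNP}
K. Frankston, J. Kahn, B. Narayanan and J. Park, Thresholds versus fractional expectation-thresholds, \emph{Ann. of Math.} 194 (2021), 475--495.

\bibitem{Frieze}
A. Frieze, On the value of a random minimum spanning tree problem, \emph{Discrete Appl. Math.} 10 (1985), 47--56.

\bibitem{FPS}
A. Frieze, W. Pegden and G. Sorkin, The distribution of minimum-weight cliques and other subgraphs in graphs with random edge weights, \emph{SIAM J. Discrete Math.} 32 (2018), 2115--2133.

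\bibitem{KK}
J. Kahn and G. Kalai, Thresholds and expectation thresholds, \emph{Combin. Probab. Comput.} 16 (2007), 495--502.

\bibitem{MNSZ}
E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, On the second Kahn--Kalai conjecture, arXiv:2209.03326.

\bibitem{MNSZ2}
E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, arXiv:2209.11347.

\bibitem{OAI}
OpenAI, The second Kahn--Kalai conjecture, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{PP}
J. Park and H. T. Pham, A proof of the Kahn--Kalai conjecture, \emph{J. Amer. Math. Soc.} 37 (2024), 235--243.

\bibitem{Pham}
H. T. Pham, A sharp version of Talagrand's selector process conjecture, with applications to rounding fractional covers and Bernoulli Sudakov minoration, preprint.

\bibitem{Tal}
M. Talagrand, Regularity of Gaussian processes, \emph{Acta Math.} 159 (1987), 99--149.

\bibitem{Tran}
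T. Tran, Fractional expectation thresholds and the ``second'' Kahn--Kalai conjecture, arXiv:2609.20546.

\bibitem{Walkup}
D. Walkup, On the expected value of a random assignment problem, \emph{SIAM J. Comput.} 8 (1979), 440--442.

\bibitem{Wastlund}
J. W\"astlund, The mean field traveling salesman and related problems, \emph{Acta Math.} 204 (2010), 91--150.

\end{thebibliography}

\end{document}
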